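\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fbar}{{\overline{\F}}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Zbar}{{\overline{\Z}}}
\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\rbar}{{\overline{r}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
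\newtheorem{lemma}{Lemma}

\begin{document}

\title{On the Fermat-type equation $x^3+y^3=Cz^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be an odd positive integer which is not divisible by $9$ and has no prime factor congruent to $1$ mod~$3$. We show that $x^3+y^3=Cz^p$ has no solution in non-zero integers with $\gcd(x,y)=1$ once the prime $p$ is large in terms of~$C$. For $C=1$ this holds for every odd prime~$p$. More generally, we treat coefficients $C$ such that $2$ is a cube modulo each prime factor of~$C$.

The proof uses a Frey representation of dimension three, together with a finiteness theorem for three-dimensional compatible systems over $\Q(\sqrt{-3})$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a positive integer $C$. The subject of this paper is the equation
\begin{equation}\label{E:main}
 x^3+y^3=Cz^p,
\end{equation}
where $p$ is an odd prime. An integer solution $(a,b,c)$ will be called \emph{non-trivial} if $abc\neq0$ and \emph{primitive} if $\gcd(a,b)=1$. For $C=1$ this is the generalized Fermat equation of signature $(3,3,p)$, and Beal's conjecture predicts that it has no such solutions. For general $C$ and large $p$ one expects only solutions with $c=\pm1$.

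The modular method breaks down whenever some elliptic curve of the lowered level resembles the Frey curve of \eqref{E:main}. For $C=1$ this is the curve of conductor $72$ arising from $2^3+1^3=9$. Quadratic reciprocity and the symplectic argument can eliminate such a curve, but only for $p$ in certain congruence classes. The following two theorems summarize the closest earlier work.

\begin{theorem}[Euler, Kraus \cite{Kraus}, Bruin \cite{Bruin}, Dahmen \cite{Dahmen}, Chen--Siksek \cite{CS}, Freitas \cite{Freitas}]\label{T:known}
The equation $x^3+y^3=z^n$ has no non-trivial primitive solutions for $3\le n\le10^9$, nor for $n$ in a set of primes of density about $0.844$ containing all odd primes $n\equiv2\pmod3$. If $n\ge17$ is prime, every non-trivial primitive solution has $3\mid c$.
\end{theorem}

\begin{theorem}[Bennett--Bruni--Freitas \cite{BBF}, sharpening \cite{BLM}]\label{T:BBF}
Let $q\ge5$ be a prime such that no elliptic curve of conductor $18q$, $36q$ or $72q$ has a rational point of order $2$ and discriminant of the form $T^2$ or $-3T^2$. If $C>1$ is a power of $q$ and $p\ge q^{2q}$, then \eqref{E:main} has no non-trivial primitive solutions. For $C=5$ there are none when $p\equiv13,19,23\pmod{24}$.
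\end{theorem}

The hypothesis on $q$ fails for all $q<53$. Our main result imposes no congruence condition on $p$ and no condition on the elliptic curves of the lowered level.

\begin{theorem}\label{T:Main}
Let $C$ be an odd positive integer, not divisible by $9$ and with no prime factor congruent to $1$ mod~$3$. Then \eqref{E:main} has no non-trivial primitive solutions for all sufficiently large primes $p$.

For $C=1$ there are none for any odd prime $p$. Hence $x^3+y^3=z^n$ has no non-trivial primitive solutions for any $n\ge3$.
\end{theorem}

This covers $C=3,5,11,15,17,23,25,\dots$, with no restriction on the number of prime factors. The identities $1^3+1^3=2$, $2^3+1^3=9$ and $2^3-1^3=7$ show that none of the three hypotheses can simply be dropped. We deduce Theorem~\ref{T:Main} from the next statement, in which the prime factors of $C$ range over a set of density $2/3$.

\begin{theorem}\label{T:General}
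Let $C$ be odd and suppose that $2$ is a cube modulo every prime factor of~$C$. For all sufficiently large primes $p$ the following hold.
\begin{enumerate}[\upshape(a)]
\item No non-trivial primitive solution of \eqref{E:main} has $3^8\mid Cc^p$. If $C$ is a power of $3$, including $C=1$, this is true for all $p\ge17$.
\item If $C$ has a prime factor $q\equiv2,5\pmod9$ and no prime factor congruent to $1$ mod~$3$, then there are no non-trivial primitive solutions.
\item If $3\nmid C$ and no sum of two coprime non-zero cubes has the same prime factors as~$C$, then there are no non-trivial primitive solutions.
\end{enumerate}
\end{theorem}

Among conditions depending only on the prime factors of $C$, the condition on sums of cubes in (c) is best possible. We do not settle \eqref{E:main} for every $C$. In particular even $C$ are not treated, and our lower bound for $p$ is not effective unless $C$ is a power of~$3$.

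The main tool is the following result on three-dimensional, conjugate self-dual, potentially automorphic compatible systems over $K=\Q(\sqrt{-3})$. We call these \emph{systems}; the precise definitions are in Section~\ref{S:systems}.

\begin{theorem}\label{T:finite}
\begin{enumerate}[\upshape(1)]
\item For every odd $N$ and every $w$, there are only finitely many systems with conductor dividing $N$ and Hodge--Tate weights in $[-w,w]$.
\item No system with trivial determinant and Hodge--Tate weights $-1,0,1$ is Steinberg at $\sqrt{-3}$ and unramified elsewhere.
\end{enumerate}
\end{theorem}

Theorems~\ref{T:Main} and~\ref{T:General} are proved in Section~\ref{S:Main}. The Frey representation used there is constructed in Section~\ref{S:Frey}, and Theorem~\ref{T:finite} is proved in Section~\ref{S:finite}.

\subsection*{Idea behind the proof}
To a solution we attach the elliptic surface
\[
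 Y^2+3(a-W^3)XY+(a^3+b^3)Y=X^3
\]
over the $W$-line. The action of $\mu_3$ on $W$ cuts out a three-dimensional representation of $G_K$ in its cohomology, whose reduction mod~$p$ is unramified outside $3Cp$. Unlike the $p$-torsion of the Frey curve, it is unramified at~$2$. The construction is a middle convolution in the sense of Katz \cite{Katz}. The idea of drawing Frey representations from rigid local systems is due to Darmon \cite{Darmon}.

We do not prove that this representation is automorphic. Following Khare and Wintenberger \cite{KW}, we lower its level by lifting it to a system of bounded conductor, and Theorem~\ref{T:finite} takes the place of the finiteness of the set of newforms. If there were solutions for infinitely many $p$, a single system would inherit from the Frey representations a congruence for its traces modulo $3\sqrt{-3}$. This congruence forces the traces modulo $3\sqrt{-3}$ to depend only on cubic residue symbols. Comparing the prime $2$ with the primes dividing $3C$ then contradicts cubic reciprocity.

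Theorem~\ref{T:finite} is in the spirit of Khare's finiteness conjectures \cite{Khare}. Its proof adapts the ``killing ramification'' induction of \cite{KW}, starting from a discriminant bound in the manner of Tate \cite{Tate}. What we propagate along the induction is finiteness instead of automorphy. This is made possible by the vanishing of adjoint Selmer groups, due to Newton--Thorne \cite{NT} and Thorne \cite{Thorne}, which needs no hypothesis on the residual image.

\section{Proof of Theorems~\ref{T:Main} and~\ref{T:General}}\label{S:Main}

Let $\omega\in K$ be a primitive cube root of unity and put $\lambda=\sqrt{-3}$. For a finite place $v$ of $K$ we write $G_v$, $I_v$, $\Frob_v$ and $Nv$ for a decomposition group, its inertia group, a geometric Frobenius and the norm. The cyclotomic character $\epsilon$ has Hodge--Tate weight~$1$. For $u\in K^\times$ we denote by $[u]\colon G_K\to\F_3$ the cubic Kummer character. We fix isomorphisms $\Qbar_\ell\simeq\mathbb{C}\supset K$ for all $\ell$.

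\subsection{Compatible systems}\label{S:systems}
A representation of $G_K$ is \emph{conjugate self-dual} if its conjugate under $\Gal(K/\Q)$ is isomorphic to its dual. A \emph{system} is a family $R=(r_\ell)_\ell$ of irreducible, conjugate self-dual, almost everywhere unramified representations $r_\ell\colon G_K\to\GL_3(\Qbar_\ell)$, taken up to isomorphism, with the following properties.
\begin{itemize}
\item Each $r_\ell$ is de Rham. For each embedding of $K$ it has three distinct Hodge--Tate weights, independent of $\ell$.
\item For every $v$ the Frobenius-semisimple Weil--Deligne representation of $r_\ell|_{G_v}$ is pure of weight $0$, has algebraic traces, and is independent of $\ell$, also when $v\mid\ell$.
\item Over some Galois CM extension of $K$ the family is attached to a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\GL_3$.
\end{itemize}
A three-dimensional representation is \emph{Steinberg} at $v$ if its monodromy operator $\mathbf N$ at $v$ has rank~$2$. Suppose that $R$ is Steinberg at $v$, with trivial determinant and weights $-1,0,1$. Then for all $\ell$
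\begin{equation}\label{E:St}
 r_\ell|_{G_v}\ \text{ is triangular with diagonal }\ (\xi\epsilon,\ \xi,\ \xi\epsilon^{-1}),\qquad \xi^3=1.
\end{equation}
This is clear for $v\nmid\ell$. For $v\mid\ell$ the twist by $\xi^{-1}$ is semistable. In its filtered module $\ker\mathbf N$ and $\ker\mathbf N^2$ have Newton number $-1$, which is the least possible Hodge number in ranks $1$ and~$2$. So they are weakly admissible, and \eqref{E:St} follows.

Let $\cU=\GL_3\rtimes\Gal(K/\Q)$, where conjugation acts by inverse transpose. Homomorphisms from Galois groups to $\cU$ are always assumed compatible with the projections to $\Gal(K/\Q)$. Since $3$ is odd, an irreducible conjugate self-dual representation of $G_K$ over $\Qbar_p$ or $\Fbar_p$, with $p$ odd, extends to a homomorphism $G_\Q\to\cU$. In the first case it can be conjugated into $\cU(\Zbar_p)$; see \cite[\S2.1]{CHT}.

Let $p\ge5$. We call $\rbar\colon G_\Q\to\cU(\Fbar_p)$ \emph{admissible} if $\rbar|_{G_{K(\zeta_p)}}$ is irreducible and if, in case $p\le7$, the elements of order $p$ in the image do not generate $\PSL_2(\F_p)$ or $3.A_6$. We use the following known lifting theorem.

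\begin{theorem}[Bellovin--Gee; Barnet-Lamb--Gee--Geraghty--Taylor]\label{T:lift}
Let $\rbar\colon G_\Q\to\cU(\Fbar_p)$ be admissible and unramified outside a finite set $S\supset\{3,p\}$. For each $\ell\in S$ let $s_\ell\colon G_{\Q_\ell}\to\cU(\Zbar_p)$ be a lift of $\rbar|_{G_{\Q_\ell}}$. Assume that over the completions of $K$ the lift $s_p$ is crystalline and potentially diagonalizable with distinct Hodge--Tate weights, and that $s_\ell$ is pure for $\ell\ne p$.

Then there is a system $R$, unramified outside $S\smallsetminus\{p\}$ and with the weights of $s_p$, such that $r_p$ lifts $\rbar|_{G_K}$ and $r_p|_{I_v}\simeq s_\ell|_{I_v}$ for $v\mid\ell\in S\smallsetminus\{p\}$.
\end{theorem}

Let us indicate how this is read off from the literature. By \cite[Corollary~1.4]{GHT}, admissibility implies adequacy over the $p$-th cyclotomic extension, both for $\rbar$ and for the irreducible six-dimensional representations induced from its twists. This is the only use of the lower bound on the prime in \cite[Propositions~3.2.1 and~3.3.1]{BLGGT}, a bound which holds in any case for $p\ge11$. So $\rbar$ acquires an ordinary crystalline automorphic lift over a Galois CM extension linearly disjoint from any given field. Then \cite[Theorem~5.2.1]{BG}, which allows primes not split in $K$, gives a potentially automorphic lift on the same local components as the $s_\ell$. It lies in a compatible family by the Brauer induction argument of \cite[Theorem~5.5.1]{BLGGT}. This family is a system by solvable descent, by purity and local-global compatibility \cite{Car1,Car2}, and by irreducibility in dimension three \cite{BR}. The assertion on inertia follows from \cite[Lemmas~1.3.2 and~1.3.4]{BLGGT}.

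\subsection{The Frey curve and the Frey representation}
Let $a,b$ be coprime non-zero integers with $D=a^3+b^3\ne0$. The usual Frey curve is
\[
 E_{a,b}\colon Y^2=X^3+3abX+b^3-a^3,\qquad \Delta=-2^43^3D^2,\qquad j=2^83^3a^3b^3/D^2 .
\]
It is semistable away from $6$, and the roots of the cubic are $\omega^ka-\omega^{-k}b$. So it has a rational point of order $2$ and full $2$-torsion over $K$. By Mazur's theorem $E_{a,b}[p]$ is irreducible for $p\ge17$. The next proposition is proved in Section~\ref{S:Frey}.

\begin{proposition}\label{P:Frey}
To $(a,b)$ one can attach conjugate self-dual representations $\rho_\ell\colon G_K\to\SL_3(\Zbar_\ell)$, with reductions $\rhobar_\ell$, having the following properties. Here $v\nmid\ell$.
\begin{enumerate}[\upshape(1)]
\item The Frobenius-semisimple Weil--Deligne representation at $v$ is pure of weight $0$, independent of $\ell$, and has traces in $K$. At $v=\lambda$, its conductor and the order of the image of inertia in it are bounded by an absolute constant.
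\item If $v\nmid3D$, then $\rho_\ell$ is unramified at $v$, and the characteristic polynomial of $\Frob_v$ depends only on $(a,b)$ mod~$v$. If also $v\nmid b$, then for a character $\chi_v$ of $\F_v^\times$ of order~$3$, with $\chi_v(0)=0$,
\begin{equation}\label{E:trace}
 Nv\cdot\tr\rho_\ell(\Frob_v)=\sum_{\substack{X,Y,Z\in\F_v\\ XYZ=D}}\chi_v\Bigl(a-\frac{X+Y+Z}{3}\Bigr).
\end{equation}
\item If $\ell\nmid3Db$, then $\rho_\ell$ is crystalline with weights $-1,0,1$ for each embedding of $K$.
\item If $v\mid D$ and $v\neq\lambda$, or if $v=\lambda$ and $3^8\mid D$, then $\rho_\ell$ is Steinberg at $v$, of the shape~\eqref{E:St}.
\item If $v\mid D$ and $v\ne\lambda$, then $\rho_\ell(I_v)$ is unipotent. The group $\rhobar_\ell(I_v)$ is trivial if $\ell\ge5$ divides $v(D)$. It is generated by a single Jordan block if $\ell\nmid v(D)$ and $\ell$ exceeds an absolute constant.
\item For every $g\in G_K$ we have $\tr\rho_3(g)\equiv0$ or $3\pmod{3\lambda}$, and the value $0$ occurs only if $[D](g)=0$. If $D$ is odd, then $\tr\rho_3(\Frob_2)\equiv0\pmod{3\lambda}$.
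\end{enumerate}
\end{proposition}

From now on $C$ is odd and $(a,b,c)$ is a non-trivial primitive solution of \eqref{E:main} with $p\ge17$, so that $D=Cc^p$. We order $a$ and $b$ so that $p\nmid b$.

Suppose that $p\nmid D$. Then $\rhobar_p$ is unramified outside $3Cp$. By Fontaine--Laffaille theory, the tame characters of inertia above $p$ occurring in $\rhobar_p$ are products of fundamental characters with exponents in $\{-1,0,1\}$. In particular, let $\theta$ be a one-dimensional constituent of $\rhobar_p$. It is unramified outside $3p$. If $\theta^m$ is unramified at $\lambda$, class field theory gives $s,t\in\{-1,0,1\}$ such that
\begin{equation}\label{E:theta}
 \theta(\Frob_\pi)^m=(\pi^s\bar\pi^t)^m\quad\text{in $\Fbar_p$, for all prime elements }\pi\nmid3p\text{ of }\Z[\omega].
\end{equation}

\begin{lemma}\label{L:lower}
Suppose that $p\nmid D$ and that $\rhobar_p$ is irreducible. Then $\rhobar_p\simeq\rbar_p$ for a system $R$ with trivial determinant, weights $-1,0,1$, and conductor dividing $3^kC^2$, where $k$ is an absolute constant. It is Steinberg at all $v\mid C$ other than $\lambda$, and also at $\lambda$ if $3^8\mid D$.
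\end{lemma}

\begin{proof}
If $\rhobar_p$ were reducible on $G_{K(\zeta_p)}$, then $3\mid p-1$ and $\rhobar_p\simeq\rhobar_p\otimes\bar\epsilon^{(p-1)/3}$. This twist adds $(p-1)/3$ to all exponents of the fundamental characters, which is impossible for $p\ge17$. So $\rhobar_p$ is admissible. It is potentially diagonalizable lifts that Theorem~\ref{T:lift} requires at $p$, and $\rho_p$ is one by \cite[Lemma~1.4.3]{BLGGT}. Apply that theorem with $S$ the set of primes dividing $3Cp$ and with the restrictions of $\rho_p$ as local lifts. The determinant of $R$ has finite order and is everywhere unramified, so it is trivial.
\end{proof}

\subsection{Powers of $3$}\label{S:three}
We prove Theorem~\ref{T:General}(a) when $C$ is a power of $3$ and $p\ge17$. Suppose that $3^8\mid D$.

The curve $E_{a,b}$ is potentially multiplicative at $3$. At $2$ it is potentially multiplicative if $c$ is even, and $\upsilon_2(\Delta)=4$ otherwise. By modularity and level lowering, the $p$-torsion of a quadratic twist of $E_{a,b}$ arises from a newform of level dividing~$48$. There are two such newforms. They correspond to an elliptic curve $E_0$ of conductor $24$ and to its twist by $-1$. The curve $E_0$ has a rational point of order $2$, and $a_7(E_0)=0$.

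If $p\mid D$, then $a_p(E_0)\equiv\pm1\pmod p$ by \cite[Proposition~3]{KO}. This is impossible, since $a_p(E_0)$ is even and at most $2\sqrt p$ in absolute value. Similarly $7\nmid D$ and $a_7(E_{a,b})=0$. Curves with $j=0$ are ordinary at $7$, so $7\nmid ab$. Hence $a^3\equiv b^3\pmod7$.

We claim that $\rhobar_p$ is irreducible. On the $36$ triples in $\F_7^3$ with $XYZ=2$, the sum $X+Y+Z$ takes the values $0,1,\dots,6$ respectively $9,3,3,6,3,6,6$ times. So at a prime above~$7$ the sum \eqref{E:trace} is $-3\pi$ up to a cube root of unity, where $\pi=2\pm\sqrt{-3}$. By purity and since the determinant is trivial, the eigenvalues of $7\rho_p(\Frob)$ are, up to a cube root of unity, the roots of
\[
 f(T)=T^3+3\pi T^2-21\bar\pi T-343 .
\]
If $\rhobar_p$ is reducible, it has an odd number of one-dimensional constituents, so one of them is conjugate self-dual. For this constituent \eqref{E:theta} holds with $m=3$, by Proposition~\ref{P:Frey}(4), and with $s+t=0$. So $f$ vanishes mod~$p$ at $7\zeta$, $\pi^2\zeta$ or $\bar\pi^2\zeta$ for some $\zeta\in\mu_3$. But up to sign
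\[
 f(7\zeta)\in147\lambda\cdot\{1,3,4\},\quad f(\pi^2\zeta)\in\pi^3\lambda\cdot\{3,9,42\},\quad f(\bar\pi^2\zeta)\in\bar\pi^3\lambda\cdot\{3,18,39\}.
\]
None of these vanishes in characteristic $p\ge17$, and the claim follows.

Now Lemma~\ref{L:lower} produces a system which is ruled out by Theorem~\ref{T:finite}(2). This proves~(a) for powers of~$3$. Together with Theorem~\ref{T:known}, it proves all our assertions for $C=1$.

\subsection{Passing to a single system}
For the rest of Theorem~\ref{T:General} we may assume that $C$ has a prime factor $q\ge5$. Suppose that there are non-trivial primitive solutions $(a_i,b_i,c_i)$ with exponents $p_i\to\infty$. Write $D_i$, $E_i$, $\rho^{(i)}_\ell$ for the associated objects. We pass to subsequences freely. We use repeatedly that two elements of a fixed finite set of algebraic numbers which are congruent modulo a prime above $p_i$ are equal once $i$ is large.

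We may assume that all $E_i[p_i]$ arise from one newform, of level supported at $6C$. Fix a prime $\ell\nmid6C$. The $\ell$-th coefficient of this newform is not $\pm(\ell+1)$. So for large $i$ we have $\ell\nmid D_i$, and the coefficient equals $a_\ell(E_i)$. The newform therefore corresponds to an elliptic curve $E_0/\Q$, and
\begin{equation}\label{E:E0}
 E_i[p_i]\simeq E_0[p_i],\qquad a_\ell(E_i)=a_\ell(E_0)\quad\text{for each $\ell\nmid6C$ and all large $i$.}
\end{equation}
These traces are even, so $E_0$ has a rational point of order~$2$. As in Section~\ref{S:three}, it follows that $p_i\nmid D_i$ for large $i$.

Next we show that $\rhobar^{(i)}_{p_i}$ is irreducible for large $i$. If not, it has a one-dimensional subrepresentation or quotient $\theta$. By Proposition~\ref{P:Frey}(1) we may assume that \eqref{E:theta} holds with $m,s,t$ independent of $i$ and $3\mid m$. Take $\pi\mid q$. Inertia at $\pi$ acts by a single Jordan block, so $\theta|_{G_\pi}$ is one of the two outer characters in \eqref{E:St}. Hence $(\pi^s\bar\pi^t)^m=(N\pi)^{\pm m}$, which gives $s=t=\pm1$. So at a fixed $v\nmid6C$ some eigenvalue of $\rho^{(i)}(\Frob_v)$ has $m$-th power congruent, and therefore equal, to $(Nv)^{\pm m}$. This contradicts purity.

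By Lemma~\ref{L:lower} and Theorem~\ref{T:finite}(1), we may now assume that one system $R$ satisfies the conclusion of that lemma for all~$i$. Fix $v\nmid3C$; this includes $v=2$. If $v\mid D_i$ for infinitely many $i$, then $\tr r_\ell(\Frob_v)=\zeta(Nv+1+Nv^{-1})$ with $\zeta\in\mu_3$, again contradicting purity. Hence
\begin{equation}\label{E:limit}
 v\nmid D_i\quad\text{and}\quad\tr r_3(\Frob_v)=\tr\rho^{(i)}_3(\Frob_v)\qquad\text{for each $v\nmid3C$ and all large $i$.}
\end{equation}
By Chebotarev's theorem all traces of $r_3$ lie in $\Z_3[\omega]$ and are congruent to $0$ or $3$ mod~$3\lambda$. A Frobenius element above $q$ has distinct eigenvalues in $K_\lambda$, so $r_3$ is defined over $K_\lambda$. The next lemma, proved in Section~\ref{S:traces}, therefore applies to its image.

\begin{lemma}\label{L:traces}
Let $G\subset\SL_3(K_\lambda)$ be a compact subgroup all of whose traces are congruent to $0$ or $3$ mod~$3\lambda$. Then the function
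\[
 \tau\colon G\to\{0,1\}\subset\F_3,\qquad \tau(g)=\tfrac13\tr g\bmod\lambda,
\]
factors through the largest abelian quotient of $G$ of exponent $3$. On this $\F_3$-vector space it is a polynomial of degree at most~$4$.
\end{lemma}

Let $\Gamma$ be the Galois group of the largest abelian extension of $K$ of exponent $3$ unramified outside $3C$. Its linear forms are the $[u]$ with $u\in\Z[\omega,1/3C]^\times$. We regard $\tau$ as a function on~$\Gamma$, and claim that
\begin{equation}\label{E:tau}
 \tau(\Frob_2)=0,\qquad\tau=1\text{ on the image of $G_v$ whenever $R$ is Steinberg at $v$.}
\end{equation}
The first equality follows from \eqref{E:limit} and Proposition~\ref{P:Frey}(6). The second follows from \eqref{E:St}, because $\epsilon\equiv1\pmod3$ on $G_K$, so that $\epsilon+1+\epsilon^{-1}\equiv3\pmod9$.

\subsection{Cubic reciprocity}
Write $(\ ,\ )_v$ for the cubic Hilbert symbol. By hypothesis, $2$ is a cube in $K_v$ for all $v\mid C$ other than $\lambda$. The product formula therefore gives, for $u\in\Z[\omega,1/3C]^\times$,
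\begin{equation}\label{E:recip}
 (u,2)_\lambda=1\iff[u](\Frob_2)=0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:General}(a) and (b)]
Suppose that $R$ is Steinberg at $v$. By \eqref{E:tau}, $\Frob_2$ is not in the image of $G_v$ in $\Gamma$. So some $u\in\Z[\omega,1/3C]^\times$ is a cube in $K_v$ but not in $K_2$.

In (a) we take $v=\lambda$, and this contradicts \eqref{E:recip}. In (b) we take $v=q$ with $q\equiv2,5\pmod9$. Since no split prime divides $C$, up to cubes $u=\omega^kn$ with $n$ an odd rational integer. As $n$ is a cube in $K_2$, we have $3\nmid k$. As $u$ is a cube in $K_q$, we have $3\mid\upsilon_q(n)$, so $n$ is a cube in $K_q$, and then so is $\omega$. This gives $9\mid q^2-1$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:General}(c)]
By (a) and \eqref{E:limit} we may assume that $\gcd(D_i,6)=1$.

\smallskip\noindent\emph{Step 1: the curve $E_0$.}
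We begin as in \cite{BBF}. Write $E_0\colon Y^2=X(X^2+mX+n)$. By \eqref{E:E0} we have $4\mid\#E_0(\F_v)$ for almost all $v$, so one of $n$ and $m^2-4n$ is a square mod~$v$. A group is not a union of two proper subgroups, so one of them is a square in $K$. After a $2$-isogeny over $\Q$, we may assume that $E_0$ has full $2$-torsion over $K$.

Let $j_0=j(E_0)$. For $\ell\mid6C$ and large $i$, the image of inertia at $\ell$ on $E_i[p_i]$ has order divisible by $p_i$ exactly when $\ell\mid C$. So $j_0$ is non-integral exactly at the primes dividing $C$. For a curve with potentially good reduction at $2$, the image of inertia has order divisible by $3$ if and only if $3\nmid\upsilon_2(\Delta)$, as one sees on the $3$-torsion. This holds for $E_i$, hence for $E_0$. So $3\nmid\upsilon_2(j_0)$.

Over $K$ the curve $E_0$ is a quadratic twist of $Y^2=X(X-A)(X+B)$ with $A,B\in\Z[\omega]$ coprime. Put $P=AB(A+B)$ and $e=\upsilon_2(P)$. Then
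\[
 j_0=2^8(A^2+AB+B^2)^3/P^2,
\]
and the odd primes of $K$ dividing $P$ are those dividing $C$.

Suppose that $e=0$. Then $A/B\notin\Q$, so two of the points of order $2$ are conjugate over $\Q$. It follows that $E_0$ is a twist of $E_{a,b}$ for some coprime integers $a,b$, and $ab\ne0$ because $j_0\ne0$. Since $\upsilon_2(j_0)\ge8$, the integer $a^3+b^3$ is odd. Its odd prime factors are the primes at which $j_0$ is non-integral. This contradicts the hypothesis on $C$.

So $e>0$. Then $\upsilon_2(j_0)=8-2e$ is non-negative and prime to $3$, whence $e\in\{2,3\}$. We may assume that $2\mid A+B$ and, after scaling by a unit, that $A\equiv1\pmod3$. Since $2$ is a cube modulo the primes dividing $C$, cubic reciprocity shows that a unit of $\Z[\omega,1/C]$ is congruent to $\pm1$ mod~$3$ if and only if it is congruent to $1$ mod~$2$. Hence $B\equiv A\equiv1\pmod2$ and $B\equiv\pm1\pmod3$. The sign is $+$ because $\lambda\nmid P$. Therefore $P\equiv2\pmod9$. Put
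\[
 \kappa=P/2^e\in\Z[\omega,1/C]^\times .
\]
The elements of $1+9\Z_3[\omega]$ are cubes, so
\begin{equation}\label{E:kappa}
 \kappa\in2^{\pm1}K_\lambda^{\times3}.
\end{equation}

\smallskip\noindent\emph{Step 2: if $\tau(\gamma)=0$, then $[\kappa](\gamma)=0$.}
The image of $G_K$ on $E_0[3]$ is $\SL_2(\F_3)$. Indeed, its order is divisible by $3$, so otherwise it lies in a Borel subgroup. In that case
\[
 j_0=(h+27)(h+3)^3/h=1728+(h^2+18h-27)^2/h\qquad\text{for some }h\in K^\times.
\]
Here $h$ is a square, because $\Delta(E_0)$ is a square in $K$. From $\upsilon_2(j_0)>0$ we get $h\equiv1\pmod2$. Then $h\equiv1\pmod4$ and $\upsilon_2(j_0)\ge8$, which is false.

Let $\tau(\gamma)=0$. Up to cubes $\Delta(E_0)=2^{2e+1}\kappa^2$, so $[\Delta(E_0)]$ is ramified at $2$. Hence $\gamma$ has a lift $g\in G_K$ with $[\Delta(E_0)](g)=0$. Such a $g$ acts on $E_0[3]$ through the quaternion group, which is the commutator subgroup of $\SL_2(\F_3)$. After multiplying $g$ by a product of commutators, we may assume that it has trace $0$ on $E_0[3]$. By Chebotarev's theorem we may take $g=\Frob_v$ with $v\nmid6C$.

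For large $i$, \eqref{E:E0} shows that $g$ has trace $0$ on $E_i[3]$, so $[2D_i^2](g)=[\Delta(E_i)](g)=0$. By \eqref{E:limit} and Proposition~\ref{P:Frey}(6), also $[D_i](g)=0$. Hence $[2](g)=0$, and so $[\kappa](\gamma)=0$.

\smallskip\noindent\emph{Step 3: the contradiction.}
By \eqref{E:kappa} we can choose coordinates $x_1,\dots,x_d$ on $\Gamma$ with $x_1=[\kappa]$. By Step~2 and Lemma~\ref{L:traces},
\[
 1-\tau=(1-x_1^2)\,Q(x_2,\dots,x_d),\qquad\deg Q\le2 .
\]
By purity the traces of $\Frob_v$ and $\Frob_v^{-1}$ are complex conjugate, so $\tau$ is an even function. Also $Q(0)=0$. Thus $Q$ is a quadratic form which omits the value $-1$, and so it is the square of a linear form $[u]$. By \eqref{E:tau} we have $[u](\Frob_2)\ne0$. Hence $(u,\kappa)_\lambda\ne1$ by \eqref{E:recip} and \eqref{E:kappa}.

On the other hand, let $v\mid C$. By \eqref{E:tau}, $[u]$ vanishes on $G_v\cap\ker[\kappa]$. So $[u]|_{G_v}$ is a multiple of $[\kappa]|_{G_v}$, and $(u,\kappa)_v=1$. At $v\nmid3C$ both $u$ and $\kappa$ are units. This contradicts the product formula.
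\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
The case $C=1$ was settled in Section~\ref{S:three}. Every integer is a cube modulo a prime not congruent to $1$ mod~$3$, so Theorem~\ref{T:General} applies. A sum of two cubes which is divisible by $3$ is divisible by $9$. So if $3\mid C$, then $3\mid c$ and we use (a).

If $3\nmid C$ we use (c). For coprime $a,b$, every prime factor of $a^2-ab+b^2$ is $3$ or is congruent to $1$ mod~$3$. If $a^3+b^3$ has the same prime factors as $C$ and $ab\ne0$, then $a^2-ab+b^2=1$ and $a^3+b^3=\pm2$. This is impossible because $C$ is odd.
\end{proof}

\subsection{A lemma on traces}\label{S:traces}

\begin{proof}[Proof of Lemma~\ref{L:traces}]
Let $g,h,k\in G$. The Cayley--Hamilton identity and its first polarization read
\begin{align*}
 g^3-1&=\tr(g)g^2-\tr(g^{-1})g,\\
 g^2h+ghg+hg^2&=\tr(h)g^2+\tr(g)(gh+hg)-\tr(g^{-1})h\\
 &\qquad+\bigl(\tr(gh)-\tr(g)\tr(h)\bigr)g+\tr(g^{-1}h).
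\end{align*}
Multiply by $k$ and take traces. The right-hand sides become divisible by $9$, so
\[
 \tau(g^3k)=\tau(k),\qquad\tau(g^2hk)+\tau(ghgk)+\tau(hg^2k)=0 .
\]
Three elements of $\{0,1\}\subset\F_3$ with sum zero are equal. Hence $\tau(gh\cdot kg)=\tau(hg\cdot kg)$. Since $kg$ is arbitrary, the first assertion follows.

Every element of $G$ is unipotent mod~$\lambda$. So we may assume that $G$ consists of integral matrices which are upper unitriangular mod~$\lambda$. Then
\[
 g_{12}g_{23}g_{31}\equiv\det(g-1)=\tr g-\tr g^{-1}\equiv0\pmod{\lambda^2}.
\]
The reductions of $g_{12}$, $g_{23}$ and $g_{31}/\lambda$ are homomorphisms $G\to\F_3$. A group is not a union of three subgroups of index $3$, so one of these homomorphisms vanishes. The normalizer of the Iwahori subgroup permutes them cyclically, so we may assume that $\lambda^2\mid g_{31}$ for all $g$. After conjugation by $\operatorname{diag}(\lambda^{1/2},1,\lambda^{-1/2})$, every $g-1$ is divisible by $\lambda^{1/2}$. So $\tr\bigl((g_1-1)\cdots(g_5-1)k\bigr)$ is divisible by $\lambda^{5/2}$, and hence by $\lambda^3$ because it lies in $K_\lambda$. Thus all fifth differences of $\tau$ vanish.
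\end{proof}

\section{A Frey representation of dimension three}\label{S:Frey}

Let $x,D$ be elements of a field containing $\mu_3$, with $3D(x^3-D)\neq0$. Consider the curves
\[
 \mathcal C_u\colon\quad XYZ=D,\qquad X+Y+Z=3u,
\]
completed by their three rational points at infinity. They have the Weierstrass form $Y^2+3uXY+DY=X^3$, with discriminant $27D^3(u^3-D)$ and a point of order $3$ at $(0,0)$. They form a rational elliptic surface over the $u$-line, with three fibres of type $I_1$ and a split fibre of type $I_9$ at infinity.

Let $\cS_{x,D}$ be the minimal smooth model of its pull-back by $u=x-W^3$. It has nine fibres of type $I_1$ and one of type $I_{27}$. The only singularity of its Weierstrass model is a point of type $A_{26}$ over $W=\infty$, which is resolved uniformly in $x$ and $D$. So the $\cS_{x,D}$ form a smooth projective family over $\Z[x,D][1/3D(x^3-D)]$.

The group $\mu_3$ acts on $\cS_{x,D}$ through $W$. Let $\chi$ be the inclusion $\mu_3\subset K^\times$ and put
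\[
 V_{x,D}=H^2(\overline{\cS}_{x,D},\Qbar_\ell(1))^\chi,
\]
with the lattice given by integral cohomology. Let $\cE$ be the sheaf $H^1(\mathcal C_u)$ on the affine $u$-line, and let $\cL$ be the Kummer sheaf of $x-u$ attached to $\chi$, extended by zero. We have $R\Gamma_c(\A^1,\cL)=0$, and $\mu_3$ acts trivially on the cohomology of the fibre at infinity. Hence
\begin{equation}\label{E:conv}
 V_{x,D}=H^1_c(\A^1,\cE\otimes\cL)(1),
\end{equation}
and the Euler characteristic formula gives $\dim V_{x,D}=3$. In characteristic zero $\cS_{x,D}$ has geometric genus $2$. Its holomorphic $2$-forms are spanned by $dW\wedge\eta$ and $W\,dW\wedge\eta$, where $\eta$ is the invariant differential. So each non-trivial eigenspace of $\mu_3$ in $H^2$ has Hodge numbers $(1,1,1)$.

\begin{lemma}\label{L:degenerate}
Let $v\nmid\ell$ and $\ell\ne3$. Let $x,D\in K_v$ satisfy $|x|=1$ and $0<|D|<|3|^{15/2}$. Then $V_{x,D}$ has a $G_v$-stable filtration with graded pieces $\xi\epsilon$, $\xi$, $\xi\epsilon^{-1}$, where $\xi$ is the cubic Kummer character of $x$ attached to $\chi$.
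\end{lemma}

\begin{proof}
We compute \eqref{E:conv} with coefficients in a finite quotient $\Lambda$ of $\Z_\ell[\omega]$, on the Berkovich line over a completed algebraic closure of $K_v$; see \cite[\S5.2 and \S7.1]{Berkovich}. Let $B$ be the open disc $|u|<|3|^{3/2}$ and let $B'$ be its complement. For every sheaf there is a $G_v$-equivariant exact triangle
\[
 R\Gamma_c(B,-)\to R\Gamma_c(\A^1,-)\to R\Gamma_c(B',-).
\]
After twisting by $\xi^{-1}$, the sheaf $\cL$ is the Kummer sheaf of $1-u/x$. It is trivial on $B$, where the binomial series for the cube root converges. Since $R\Gamma_c(B,\Lambda)=R\Gamma_c(\A^1,\Lambda)=\Lambda(-1)[-2]$, we get
\[
 R\Gamma_c(B',\Lambda)=0,\qquad R\Gamma_c(B',\cL)=\Lambda(-1)[-1].
\]
On the neighbourhood $|3u|^3>|D|$ of $B'$, the curve $\mathcal C_u$ is $XY(1-X-Y)=D/(3u)^3$, which is a Tate curve. There $\cE$ is an extension of $\Lambda(-1)$ by $\Lambda$. So $R\Gamma_c(B',\cE)=0$, and $R\Gamma_c(B',\cE\otimes\cL)$ is an extension of $\Lambda(-2)$ by $\Lambda(-1)$, placed in degree~$1$. Finally,
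\[
 R\Gamma_c(B,\cE\otimes\cL)=R\Gamma_c(B,\cE)=R\Gamma_c(\A^1,\cE)=\Lambda[-1].
\]
For the last equality, the zero section and the components of the $I_9$ fibre span a subgroup of index $3$ in $H^2$ of the rational elliptic surface. So the only contribution is $H^1$ of that split fibre. Now twist by $\epsilon$ and pass to the limit over $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Frey}]
Let $\rho_\ell$ be $V_{a,D}$ with $D=a^3+b^3$. The surface is defined over~$\Q$. Complex conjugation interchanges the two non-trivial eigenspaces of $\mu_3$, and the cup product puts them in duality. So $\rho_\ell$ is conjugate self-dual.

(1) Purity is the weight-monodromy theorem for surfaces \cite{RZ}. The $\chi$-part of the cohomology is concentrated in degree $2$. So \cite[Theorem~0.1]{Saito}, applied to the elements of $\mu_3$, shows that the traces lie in $K$ and are independent of $\ell$. Purity then determines the monodromy operator. A finite subgroup of $\GL_3(\mathbb C)$ with traces in $K$ has bounded order, and this bounds the conductor at~$\lambda$.

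(3) The surface has good reduction at the primes not dividing $3Db$, and the Hodge numbers were found above.

(2) Along the divisor $x^3=D$ the surface acquires a singularity $st=W^3$. Its vanishing cycles form the lattice $A_2$, and the local monodromy has order~$3$. After the substitution $D=x^3+y^3$, the sheaf $V$ is therefore unramified along $y=0$. By purity of the branch locus it extends to a lisse sheaf over $\Z[\omega][x,y][1/3\ell(x^3+y^3)]$. This gives the first assertion. Formula \eqref{E:trace} is the trace formula for \eqref{E:conv}.

(4) This follows from Lemma~\ref{L:degenerate} and (1).

(5) Let $g_0$ be the topological monodromy of $V$ around $D=0$. It is a fixed element of $\GL_3(\Z[\omega,1/3])$, up to conjugacy. By Abhyankar's lemma, $I_v$ acts through its tame quotient, with a generator acting as $g_0^{v(D)}$. Lemma~\ref{L:degenerate} and purity, applied with $v(D)=1$, show that $g_0$ is unipotent with a single Jordan block. The same holds mod~$\ell$ for almost all $\ell$, and $g_0^\ell\equiv1\pmod\ell$ for $\ell\ge5$.

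We can now check that the determinant is trivial. It has Hodge--Tate weight $0$, so it has finite order. By (1), (2) and (5) it is unramified outside $\lambda$. If $3^8\mid D$, it is trivial on $G_\lambda$ by Lemma~\ref{L:degenerate}, hence trivial. In general, let $v\nmid3D$. By (2), its value at $\Frob_v$ does not change if we replace $(a,b)$ by a coprime pair congruent to $(a,b)$ mod~$v$ and to $(1,-1)$ mod~$3^8$. So this value is~$1$.

(6) Let $v\nmid6Dab$ and let $T$ be the sum in \eqref{E:trace}. The curve $\mathcal C_a/\F_v$ has a point of order $3$, and its discriminant $-(3Db)^3$ is a cube. Since $Nv\equiv1\pmod3$, all its $3$-torsion is rational. So the number of non-zero terms of $T$ is
\[
 (Nv-1)^2-(\#\mathcal C_a(\F_v)-3)\equiv3\pmod9 .
\]
Group these terms into orbits under cyclic permutation of $X,Y,Z$. Each orbit of length three contributes $3$ mod~$3\lambda$. The fixed points are the $(d,d,d)$ with $d^3=D$. If $D$ is not a cube mod~$v$, we get $T\equiv3$. If it is a cube, the number of orbits of length three is divisible by $3$, and
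\[
 T\equiv\sum_{d^3=D}\chi_v(a-d)\pmod{3\lambda}.
\]
The product of these three values is $\chi_v(-b^3)=1$. So either they are all equal and $T\equiv3$, or they are all distinct and $T\equiv0$. The first assertion follows by Chebotarev's theorem.

For $d^3=D$ we have $(a+b-d)^3=3(a+b)(a-d)(b-d)$. Thus $\chi_v(a-d)\chi_v(b-d)$ does not depend on $d$, and $T$ mod~$3\lambda$ is symmetric in $a$ and $b$. By Chebotarev's theorem the same is true of the function $\tr\rho_3$ mod~$3\lambda$. To evaluate it at $\Frob_2$ for odd $D$, we may therefore assume that $a$ is even and $b$ is odd, and use \eqref{E:trace}. Multiplying $X,Y,Z$ by $\omega$ multiplies that sum by $\chi_2(\omega)\ne1$, so the sum is~$0$.
\end{proof}

\section{Finiteness of compatible systems}\label{S:finite}

In this section $\rbar_\ell$ denotes the semisimplified reduction of $r_\ell$. We need three lemmas. The last two are proved in Sections~\ref{S:cryst} and~\ref{S:disc}.

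\begin{lemma}\label{L:rigid}
Fix an odd prime $\ell$, integers $N,w$ and a representation $\rbar$. Only finitely many systems with conductor dividing $N$ and weights in $[-w,w]$ satisfy $\rbar_\ell\simeq\rbar$.
\end{lemma}

\begin{proof}
Suppose that $r_\ell$ is reducible on an open subgroup. As its weights are distinct, it is induced from an algebraic Hecke character of a cubic extension. The discriminant, conductor and infinity type are bounded, so there are finitely many such systems. We discard them. For the others, $r_\ell$ is irreducible on $G_{F(\zeta_{\ell^\infty})}$ for every finite $F/K$.

There are finitely many inertial types of dimension $3$ and bounded conductor. So the remaining $r_\ell$ all become semistable above $\ell$ over one finite extension of $K$. Each has a lattice over $\Zbar_\ell$ with reduction $\rbar$. It therefore gives a point of $\operatorname{Spec}R^\square[1/\ell]$, where $R^\square$ is the Noetherian ring classifying lifts of $\rbar$ unramified outside $N\ell$. These points lie in the closed subscheme $\mathcal X$ defined by two conditions: the lift has the same trace as its conjugate dual, and it is semistable over the chosen extension with weights in $[-w,w]$. The second condition is closed by \cite[Theorem~2.5.5]{Kisin}.

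Deformations of an irreducible representation are determined by their traces. So a first-order deformation of $r_\ell$ satisfying the two conditions defines a class in $H^1_g(\Q,\ad r_\ell)$, where $G_\Q$ acts through $\cU$. By purity this group is $H^1_f(\Q,\ad r_\ell)$. It injects into $H^1_f(F^+,\ad r_\ell)$, where $F$ is a CM field over which the system is automorphic. The main theorem of \cite{Thorne} states that this last group vanishes when $r_\ell|_{G_{F(\zeta_{\ell^\infty})}}$ is irreducible.

So all such first-order deformations are trivial. By induction on the length, so are the deformations over all Artinian quotients of the local ring of $\mathcal X$ at $r_\ell$. The trace is therefore constant on every irreducible component of $\mathcal X$ through this point. Since $\mathcal X$ has finitely many components, the lemma follows.
\end{proof}

\begin{lemma}\label{L:cryst}
Let $q\ge5$ be prime. Every $\rbar\colon G_{\Q_q}\to\cU(\Fbar_q)$ has a lift to $\cU(\Zbar_q)$ which, over the completion of $K$, is crystalline and potentially diagonalizable, with distinct Hodge--Tate weights bounded in terms of $q$ alone.
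\end{lemma}

\begin{lemma}\label{L:disc}
Let $\rbar\colon G_K\to\GL_3(\Fbar_3)$ be semisimple, conjugate self-dual and unramified outside~$\lambda$. Then its image has order at most $371$. If $\rbar(G_\lambda)$ is a $3$-group, then $\rbar$ is trivial.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:finite}]
We start with (2). For such a system $\rbar_3(G_\lambda)$ is a $3$-group by \eqref{E:St}. By Lemma~\ref{L:disc} the group $G=r_3(G_K)$ is pro-$3$. As $K$ has class number one, $I_\lambda$ surjects onto the Frattini quotient of $G$, hence onto $G$. So $r_3$ is triangular by \eqref{E:St}, contrary to irreducibility.

We prove (1) for all $w$ at once, by induction on the number of primes $q\ge5$ dividing $N$. We may assume that $3\mid N$. If $N$ is a power of $3$, Lemma~\ref{L:disc} and Hermite's theorem leave finitely many possibilities for $\rbar_3$, and Lemma~\ref{L:rigid} concludes.

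Now let $N=q^kN'$ with $q\ge5$ and $q\nmid N'$. By Lemma~\ref{L:rigid} it suffices to show that there are finitely many possibilities for $\rbar_q$. Its conductor away from $q$ divides $N'$. There are three cases.

\smallskip\noindent\emph{Case 1: $\rbar_q$ is admissible.}
Apply Theorem~\ref{T:lift}, with the restrictions of $r_q$ at the primes dividing $N'$ and the lift from Lemma~\ref{L:cryst} at $q$. It shows that $\rbar_q$ also comes from a system of conductor dividing $N'$, with weights bounded in terms of $q$. There are finitely many of these by induction.

\smallskip\noindent\emph{Case 2: $\rbar_q$ is a sum of characters, or is irreducible and not admissible.}
In the latter situation it is induced from a subfield of $K(\zeta_q)$, or its image normalizes an irreducible subgroup of bounded order. So the image always has an abelian normal subgroup of bounded index. Finiteness follows from Hermite's theorem and class field theory.

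\smallskip\noindent\emph{Case 3: $\rbar_q=\sigma\oplus\theta$ with $\sigma$ irreducible of dimension $2$.}
Class field theory gives finitely many $\theta$. Reduce a model of $r_q$ with values in $\cU(\Zbar_q)$. By duality the reduction has both a stable line and a stable plane, so it is the orthogonal sum of $\theta$ and $\sigma$. Hence $\sigma$ extends to $G_\Q\to\GL_2\rtimes\Gal(K/\Q)$, and the $\GL_2$-component of complex conjugation is a symmetric matrix $M$.

On $\PGL_2$ the inverse transpose is conjugation by $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. So the projectivization of $\sigma$ extends to $G_\Q\to\PGL_2(\Fbar_q)$, sending complex conjugation to $MJ$, which has trace~$0$. By Tate's lifting theorem it lifts to an odd representation $\tilde\sigma\colon G_\Q\to\GL_2(\Fbar_q)$ unramified outside $N$. As $N$ is odd, after a twist $\det\tilde\sigma$ is tamely ramified. The images of wild inertia then inject into $\PGL_2$, so $\tilde\sigma$ has bounded conductor. By Serre's conjecture \cite{KW} there are finitely many $\tilde\sigma$. Finally, $\sigma$ is a twist of $\tilde\sigma|_{G_K}$ by a character of bounded conductor.
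\end{proof}

\subsection{Crystalline lifts}\label{S:cryst}
For $\GL_n$, crystalline lifts are constructed in \cite{EG}. We use the same device of varying unramified twists, which is elementary in dimension three.

\begin{proof}[Proof of Lemma~\ref{L:cryst}]
Let $L/\Q_q$ be finite unramified. Let $\cO$ be a large enough $q$-adic coefficient ring, with uniformizer $\varpi$, and put $A=\cO[[T]]$. Let $M$ be a finite free $A$-module with $G_L$-action, and let $\overline M$ be its reduction modulo the maximal ideal. Let $w$ be a $2$-cocycle in $M$, and $\bar z$ a $1$-cochain in $\overline M$ with $d\bar z=\bar w$. We use two facts.
\begin{enumerate}[(i)]
\item If $H^2(G_L,\overline M)=0$, then $\bar z$ lifts to a cochain $z$ with $dz=w$.
\item If $M$ is an $\cO$-valued character times the unramified character $\Frob\mapsto1+T$, then the same holds after specializing $T$ to some element of the maximal ideal of $\Zbar_q$.
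\end{enumerate}
The first follows by d\'evissage. For the second we may assume that $\overline M=\bar\epsilon$, by local duality. The cochain complex of $M$ is then quasi-isomorphic, compatibly with base change, to a complex $(f_1,\dots,f_h)\colon A^h\to A$ in degrees $1$ and $2$, where the $f_k$ are non-units. The lifting problem becomes one equation $\sum f_k(T)(z_k+Z_k)=w_0(T)$ in topologically nilpotent unknowns $T,Z_k$, where the $z_k\in\cO$ are given and $w_0$ is a non-unit. By local duality $H^2(G_L,M/\varpi)$ is finite, so some $f_k$ is not divisible by $\varpi$. A non-unit power series not divisible by $\varpi$ has a zero in the open unit polydisc. This proves (ii).

All our lifts will be built from representations induced from crystalline characters of unramified extensions of degree $f\le6$. The weights of a crystalline lift of a given character can be shifted by arbitrary multiples of $q^f-1$. So we can keep the weights bounded and distinct, and arrange in any extension that those of each constituent exceed those of the next by at least $2$. Such extensions are crystalline, since $H^1_f=H^1$ for the modules involved. They are potentially diagonalizable by \cite[\S1.4]{BLGGT}.

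\smallskip\noindent\emph{Split $q$.}
Here $\rbar$ takes values in $\GL_3$. If it has at most two constituents, lift them and use~(i). Otherwise it is triangular with diagonal $\chi_1,\chi_2,\chi_3$. If $\chi_1/\chi_3\ne\bar\epsilon$, lift the two entries just above the diagonal by (ii), twisting the lifts of $\chi_1$ and $\chi_3$, and lift the corner by~(i). If $\chi_1/\chi_3=\bar\epsilon$, then after dualizing if necessary $\chi_2/\chi_3\ne\bar\epsilon$. Lift the entry $(1,2)$ by (ii). Then twist the lift of $\chi_3$ by a new variable, lift the entry $(2,3)$ over $A$ by (i), and lift the corner by (ii).

\smallskip\noindent\emph{Inert $q$.}
Let $L_f$ be the unramified extension of degree $f$. Call a character of $L_{2f}^\times$ \emph{orthogonal} if it is trivial on $L_f^\times$. These are the characters which extend to $G_{L_f}\to\GL_1\rtimes\Z/2$. An orthogonal character mod~$q$ has orthogonal crystalline lifts $u\mapsto\prod_\iota\iota(u/\bar u)^{k_\iota}$, where $\iota$ runs over the embeddings up to conjugation.

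An irreducible representation of $G_{L_2}$ of dimension $f$ is induced from a character $\theta$ of~$L_{2f}$. It is conjugate self-dual only if an odd power of Frobenius inverts $\theta$. This is impossible for $f=2$. For $f=3$ the representation extends to $\cU$ exactly when $\theta$ is orthogonal. So if $\rbar|_{G_{L_2}}$ has no isotropic stable line, then it is an orthogonal sum of three orthogonal characters, or is induced from an orthogonal character of $L_6$. In both cases we lift the characters.

Otherwise $\rbar$ normalizes a Borel subgroup of $\GL_3$. Its diagonal part is given by an arbitrary character $\chi_1$ and an orthogonal character $\chi_2$ of $G_{L_2}$. Lift both, and let $\alpha$ be the ratio of the lifts. The Lie algebra of the unipotent radical is $M\oplus\bigwedge^2M$ with $M=\Ind_{L_2}^{\Q_q}\alpha$. We must lift a cocycle $y$ in $M$ and a cochain $z$ in $\bigwedge^2M$ with $dz=-\frac12[y,y]$. By Shapiro's lemma the problem for $y$ is one for $\alpha$ over $L_2$.

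If $\bar\alpha=\bar\epsilon$, then $\bigwedge^2\overline M$ equals $\bar\epsilon^2\neq\bar\epsilon$ on inertia, and we lift $y$ by (ii) and $z$ by (i). If $\bar\alpha\ne\bar\epsilon$, we twist the lift of $\chi_1$ by $\Frob\mapsto1+T$, which twists $\bigwedge^2M$ in the same way. Then we lift $y$ over $A$ by (i) and $z$ by (ii).
\end{proof}

\subsection{A discriminant bound}\label{S:disc}
Ramification breaks are taken in the upper numbering. The bound $11/3$ below is a case of a theorem of Abrashkin \cite{Abrashkin}. We need slightly more, so we argue directly.

Let $F/K_\lambda$ have ramification index $e$. Recall that a cubic character of $G_F$ has break at most~$3e$. If it is ramified and is the Kummer character of an element of the unit group $U_F^k$ with $k\ge1$, then its break is at most $3e-k$ and is prime to~$3$.

\begin{lemma}\label{L:cup}
Let $\phi,\psi\colon G_F\to\F_3$ be ramified characters, where $\psi$ has break $s<3e$. After an unramified extension of $F$, the cup product $\psi\cup\phi$ is the coboundary of a cochain which vanishes on $G_F^u$ for $u>3e+s/3$. If $\phi$ is the Kummer character of a unit, then this cochain vanishes for $u>3e+(s-1)/3$, and also for $u>7$ in case $e=2$.
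\end{lemma}

\begin{proof}
Let $\psi$ cut out $M/F$, with group $\langle\sigma\rangle$. After an unramified extension the cup product vanishes in $H^2$. So $\phi$ is the Kummer character of $N_{M/F}\gamma$ for some $\gamma\in M^\times$, which is a unit in the second case. By Shapiro's lemma $\gamma$ gives a cocycle with values in $\F_3[\langle\sigma\rangle]$. Modulo $(\sigma-1)^2$ its two coordinates are $\phi$ and a cochain with coboundary $\pm\psi\cup\phi$. On $G_M$ this cochain is, up to sign, the Kummer character of a conjugate of $\sigma\gamma/\gamma$.

This element lies in $U_M^s$, and in $U_M^{s+1}$ if $\gamma$ is a unit. So its break over $M$ is some $m\le9e-s$, respectively $m\le9e-s-1$. Over $F$ this corresponds to $s+(m-s)/3$, which gives the first two bounds. For $e=2$ the second bound is at most $7$ unless $s=5$. In that case $m\le12$ is prime to $3$, so $m\le11$ and we again get~$7$.
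\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:disc}]
Let $\rbar$ cut out $L/K$, with group $G$ and ramification groups $I^u$ at $\lambda$. The root discriminant of $L$ is $3^{(1+\delta)/2}$, where
\[
 \delta=\int_{-1}^\infty\Bigl(1-\frac1{|I^u|}\Bigr)\,du .
\]
We claim that $\delta\le365/81$. The wild inertia group is unipotent, so it has exponent dividing~$3$. If it is abelian, all breaks are at most $3$, and
\begin{equation}\label{E:abelian}
 \delta\le4\,(1-1/|I^0|).
\end{equation}

Suppose that it is not abelian. Then it fixes a unique flag, so $\rbar|_{G_\lambda}$ is triangular, with diagonal $\chi_1,\chi_2,\chi_3$ in a well-defined order. By self-duality $\chi_2/\chi_3$ is the conjugate of $\chi_1/\chi_2$. Over a field $F$ on which these ratios are trivial, a twist of $\rbar$ is unitriangular. Its two entries just above the diagonal are $\Fbar_3$-linear combinations of characters $\phi_k\colon G_F\to\F_3$, and the coboundary of the corner is their cup product, up to sign. So after an unramified extension the corner is a linear combination of the cochains $\eta_{kl}$ given by Lemma~\ref{L:cup} for the pairs $k<l$, of the products $\phi_k\phi_l$, and of cubic characters.

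If $\chi_1\ne\chi_2$, take $F/K_\lambda$ Galois with $e=2$. The two entries just above the diagonal are eigenvectors of $\Gal(F/K_\lambda)$ in $F^\times\otimes\Fbar_3$ with non-trivial eigencharacters, so the valuation kills them. Hence the $\phi_k$ can be taken to be Kummer characters of units. By Lemma~\ref{L:cup} all breaks over $K_\lambda$ are at most $7/2$, and $\delta<9/2<365/81$.

If $\chi_1=\chi_2$, take $F=K_\lambda$. Modulo the unramified one, its cubic characters have a basis $\phi_1,\phi_2,\phi_3$ with breaks $1,2,3$. The cochains $\eta_{12},\eta_{13},\eta_{23}$ vanish beyond $3$, $10/3$, $11/3$ respectively. Beyond $2$, every cubic character of an unramified extension of $K_\lambda$ is a multiple of $\phi_3$. So $|I^u|$ is at most $81,9,3,1$ for $u>2,\,3,\,10/3,\,11/3$ respectively, and
\[
 \delta\le\frac{14}3-\frac1{81}-\frac1{27}-\frac19=\frac{365}{81}.
\]
This proves the claim.

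Poitou's unconditional bound \cite{Poitou} says that the root discriminant of a totally complex field of degree $n$ satisfies
\[
 \log\operatorname{rd}\ \ge\ \gamma+\log4\pi-6.860404\,n^{-2/3},\qquad\gamma+\log4\pi=3.10823\ldots
\]
For $L$ the left side is at most $\frac{223}{81}\log3=3.02457\ldots$ Hence $n\le742$ and $|G|\le371$.

Now suppose that $\rbar(G_\lambda)$ is a $3$-group. Since $\rbar$ is semisimple, $G$ has no non-trivial normal $3$-subgroup. So $G$ acts faithfully on the cosets of a Sylow $3$-subgroup. If $27$ divides $|G|$, there are at least $9$ cosets, and therefore $|G|\in\{270,297,351\}$. Such a group is solvable. Its Fitting subgroup is then cyclic of order dividing $10$, $11$ or $13$ and contains its own centralizer. This is impossible when $27$ divides $|G|$.

Thus $|I^0|\le9$ and \eqref{E:abelian} applies. Poitou's bound now gives $|G|\le19,7,2$ for $|I^0|=9,3,1$ respectively. In each case $I^0$ has index at most $2$, so it is normal, hence trivial. Then $L/K$ is unramified of degree at most $2$, and $L=K$.
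\end{proof}

\end{document}
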